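\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbf A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

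\begin{document}

\title{Intersections of Special Subvarieties Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Gross--Zagier bound on the primes dividing a difference of singular moduli to all special subvarieties of the moduli space $\Ag$ of principally polarized Abelian varieties. If a CM point $x$ does not lie on a special subvariety $Z$, then their reductions can meet only in characteristic $p\le\max(2g,\Delta(x)\Delta(Z))$, where $\Delta$ is a discriminant. The exponent of each discriminant is best possible. Using the recently announced Hodge conjecture for CM Abelian varieties, we also treat two arbitrary special subvarieties: if $p>\max(2g,\Delta(Z_1)\Delta(Z_2))$, then every point at which $Z_1$ and $Z_2$ meet modulo $p$ lifts to a point of $Z_1\cap Z_2$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{intro}

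Let $L=\Z^{2g}$ with its standard symplectic form, and put $V=L\otimes\Q$. Let $\Ag$ be the coarse moduli scheme of principally polarized Abelian varieties of dimension $g$. Thus
\[
\Ag(\C)=\Sp(L)\backslash\mathbb H_g,
\]
where $\mathbb H_g$ is the space of polarized Hodge structures of type $\{(-1,0),(0,-1)\}$ on $V$. Given $h\in\mathbb H_g$ with Mumford--Tate group $G$, the image $Z$ of $G(\R)^+h$ in $\Ag(\C)$ is a closed subvariety defined over $\Qbar$. The subvarieties obtained in this way are called \emph{special}. Those of dimension zero are the CM points. The group $G$ is connected and reductive, contains the scalars, and is determined by $Z$ up to conjugation by $\Sp(L)$. We write $\fg\subseteq\End(V)$ for its Lie algebra.

\begin{defn}
The discriminant of $Z$ is the positive integer
\[
\Delta(Z)=\bigl|\det\bigl(\tr(a_ia_j)\bigr)\bigr|,
\]
where $(a_i)$ is a $\Z$-basis of $\fg\cap\End(L)$.
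\end{defn}

Discriminants of this kind are familiar from homogeneous dynamics \cite{EMV}. If $g=1$ and $x$ has complex multiplication by the order of discriminant $d$, then $\Delta(x)=|d|$.

\medskip
Fix a prime $p$ and a place of $\Qbar$ above it, with residue field $k=\overline{\mathbb F}_p$. For a closed subvariety $Y$ of $\Ag$ over $\Qbar$, let $\overline Y\subseteq\Ag(k)$ be the special fibre of the Zariski closure of $Y$ over the valuation ring of this place. For any two special subvarieties we have
\begin{equation}\label{inclusion}
\overline{Z_1\cap Z_2}\ \subseteq\ \overline{Z_1}\cap\overline{Z_2}.
\end{equation}

\begin{question}\label{question}
Are the primes for which \eqref{inclusion} is strict bounded by a polynomial in $\Delta(Z_1)$ and $\Delta(Z_2)$?
\end{question}

When $g=1$, this asks about the primes dividing a difference of singular moduli. Although such a difference can have a very large norm, Gross and Zagier \cite{GZ} showed, for coprime fundamental discriminants $d_1$ and $d_2$, that each prime factor divides a positive integer of the form $(d_1d_2-t^2)/4$. In particular, it is at most $d_1d_2/4$ (see also \cite{Kaneko}). Goren and Lauter \cite{GL} obtained a polynomial bound for a simple CM point of $\mathcal A_2$ and the locus of products of elliptic curves. The primes of bad reduction of CM curves of genus $3$ are bounded in \cite{KLLNOS}. For certain CM cycles and special divisors on Hilbert modular surfaces and orthogonal Shimura varieties, there are exact formulas \cite{BY}, \cite{AGHM}.

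In these works the subvarieties are cut out by endomorphisms, and a point of intersection produces too many endomorphisms of small degree on a single Abelian variety. A general special subvariety has no such description. For example, the generic member of one of Mumford's families in $\mathcal A_4$ has endomorphism ring $\Z$ \cite{Mumford}. We know of no earlier answer to Question \ref{question} which applies to arbitrary special subvarieties. Our first result answers it when one of the two is a point.

\begin{theorem}\label{point}
Let $x\in\Ag(\Qbar)$ be a CM point and let $Z$ be a special subvariety which does not contain $x$. If the reduction of $x$ lies on $\overline Z$, then
\[
p\le\max\bigl(2g,\ \Delta(x)\Delta(Z)\bigr).
\]
\end{theorem}

\begin{remark}
The Abelian variety corresponding to $x$ need not be simple, and its endomorphism ring need not be a maximal order. There is no condition on the dimension of $Z$ or on the Newton polygon of the reduction.
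\end{remark}

\begin{remark}
Neither discriminant can be replaced by a smaller power of itself. Let $p\equiv3\pmod4$ and $p>3$. The curve $E:y^2=x^3-x$ is supersingular at $p$, and its Frobenius endomorphism has square $-p$. By Deuring's lifting theorem \cite{Deuring}, $E$ has the same reduction as a curve $E'$ whose endomorphism ring has discriminant $-p$ or $-4p$. The points $E^g$ and $(E')^g$ of $\Ag$ are then distinct and congruent. The first has discriminant $4g^2$ and the second has discriminant at most $4g^2p$. Either one can play the role of $Z$.
\end{remark}

The same quantity also bounds the depth of a congruence. Let $W=W(k)$ be the ring of Witt vectors. We fix an isomorphism $\C\simeq\C_p$ inducing the chosen place of $\Qbar$. A principally polarized Abelian scheme over $W\subset\C_p$ is said to \emph{belong to} $Z$ if its geometric generic fibre is a point of $Z$.

\begin{theorem}\label{depth}
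Let $x$ be a CM point which does not lie on the special subvariety $Z$. Suppose that $p>2g$ and $p\nmid\Delta(x)\Delta(Z)$. If two principally polarized Abelian schemes over $W$, belonging to $\{x\}$ and to $Z$ respectively, are isomorphic modulo $p^n$, then
\[
p^n\le\Delta(x)\Delta(Z).
\]
\end{theorem}

Finally, we answer Question \ref{question} in general.

\begin{theorem}\label{general}
Let $Z_1$ and $Z_2$ be special subvarieties of $\Ag$, and suppose that
\[
p>\max\bigl(2g,\ \Delta(Z_1)\Delta(Z_2)\bigr).
\]
Then every point of $\overline{Z_1}\cap\overline{Z_2}$ is the reduction of a principally polarized Abelian scheme over $W$ which belongs to both $Z_1$ and $Z_2$. In particular, \eqref{inclusion} is an equality.
\end{theorem}

\begin{remark}\label{dependence}
The proof of Theorem \ref{general} uses the Hodge conjecture for CM Abelian varieties, which we quote from the recent preprint \cite{OpenAI}. This input appears only in section \ref{proofgeneral}. Theorems \ref{point} and \ref{depth} do not depend on it. Neither does Theorem \ref{general} at supersingular points (see Remark \ref{supersingular}).
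\end{remark}

The components of $Z_1\cap Z_2$ are special, so they contain CM points, and these have potentially good reduction. Each component therefore has a non-empty reduction of the same dimension, and Theorem \ref{general} gives the following.

\begin{cor}
For $p$ as in Theorem \ref{general}, we have
\[
\dim\bigl(\overline{Z_1}\cap\overline{Z_2}\bigr)=\dim(Z_1\cap Z_2).
\]
In particular, $\overline{Z_1}$ and $\overline{Z_2}$ are disjoint if $Z_1$ and $Z_2$ are, and $\overline{Z_1}\subseteq\overline{Z_2}$ only if $Z_1\subseteq Z_2$.
\end{cor}

At a point of $\overline{Z_1}\cap\overline{Z_2}$, both Lie algebras act on the homology of one Abelian variety. We consider the polynomial whose roots are the squared sines of the angles between them. It is the same in every $\ell$-adic realization and in the crystalline one, and its lowest non-zero coefficient yields a positive integer $m\le\Delta(Z_1)\Delta(Z_2)$. For $g=1$ this is the integer $d_1d_2-t^2$ above. The use of a small Gram determinant to bound $p$ goes back to \cite{GZ} and \cite{Kaneko}. What we add is that the Lie algebras can take the place of the rings of endomorphisms, and that the point lifts as soon as $p>2g$ and $p\nmid m\Delta(Z_1)\Delta(Z_2)$.

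\medskip
Section \ref{background} states the results of Kisin that we need. Section \ref{good} shows that they apply when $p>2g$ and $p\nmid\Delta(Z)$. Section \ref{angles} bounds the denominators of the polynomial just described, and section \ref{main} contains the Main Lemma, which produces the lift. Theorems \ref{point}, \ref{depth} and \ref{general} are proved in the last three sections.

\section{Background on reductions of special subvarieties}\label{background}

Let $A$ be a principally polarized Abelian variety over $k$, and write $\End^0(A)=\End(A)\otimes\Q$. For a prime $v\ne p$, put $O_v=\Z_v$ and let $H_v$ be the $v$-adic Tate module of $A$. Put $O_p=W$ and let $H_p$ be the $W$-dual of $H^1_{\rm cris}(A/W)$. Let $K_v$ be the field of fractions of $O_v$, and abbreviate $K_p$ to $K$. The trace of an element of $\End^0(A)$ on $H_v\otimes K_v$ is rational and independent of $v$.

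We denote by $\pi$ the Frobenius endomorphism of a model of $A$ over a finite field of sufficiently divisible degree. By Tate's theorem (\cite{Tate}, and \cite{WM} for $v=p$),
\begin{equation}\label{tate}
\End^0(A)\otimes K_v=\{a\in\End(H_v\otimes K_v):a\pi=\pi a\}.
\end{equation}
If $p>2$, Grothendieck--Messing theory \cite{Messing} identifies the polarized lifts of $A$ to $W$ with the Lagrangian direct summands of $H_p$ which lift the Hodge filtration of $H_p/pH_p$. Lifts which agree modulo $p^n$ have filtrations which agree modulo $p^n$.

\begin{defn}
Let $D$ be a free $W$-module of finite rank and let $\cG\subseteq\GL(D)$ be a closed reductive subgroup scheme. A direct summand $F\subseteq D$ is $\cG$-split if it is the weight $1$ part of a cocharacter of $\cG$ whose weights on $D$ lie in $\{0,1\}$.
\end{defn}

\begin{theorem}[Kisin]\label{kisin}
Let $Z$ be a special subvariety with group $G$. Assume that $p>2$ and that the Zariski closure $\cG$ of $G$ in $\GL(L\otimes\Z_p)$ is reductive. Then each point of $\overline Z$ is the reduction of a principally polarized Abelian scheme $\bA$ over $W$ belonging to $Z$. For any $\bA$ belonging to $Z$, with special fibre $A$, there are isomorphisms $i_v:L\otimes O_v\to H_v$, respecting the symplectic forms up to units, with the following properties. We use the $i_v$ as identifications.
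\begin{enumerate}[\rm(a)]
\item The Hodge filtration $F\subset H_p$ of $\bA$ is $\cG_W$-split. Conversely, if $F'$ is $\cG_W$-split and $F'\equiv F\pmod p$, then the lift of $A$ defined by $F'$ belongs to $Z$.
\item We have $\pi\in G(K_v)$ for all $v$. There is a $\Q$-subspace $\fa\subseteq\End^0(A)$ such that, for all $v$, the centralizer of $\pi$ in $\fg\otimes K_v$ is $\fa\otimes K_v$.
\item There is a CM Abelian variety $B$ over $\Qbar$, with $H_1(B(\C),\Q)=V$ and Mumford--Tate group contained in $G$, and there is a quasi-isogeny from the reduction of $B$ to $A$ with the following property. For every $G$-invariant tensor $s$ on $V$ and every $v$, it carries the realization at $v$ of the Hodge class $s$ to $i_v(s)$.
\end{enumerate}
\end{theorem}

We indicate where these statements are found. Let $\mathcal S$ be the integral canonical model of the Shimura variety of $G$, with level $\cG(\Z_p)$ at $p$ and sufficiently small level away from $p$. It is smooth, and it is finite over $\Ag$ \cite[\S2.3]{Kisin10}. The closure of $Z$ is therefore the image of one geometric component of $\mathcal S$, and each $k$-point of that component lifts to $W$. The isomorphism $i_p$ and the description (a) of the completed local rings of $\mathcal S$ are in \cite[\S\S1.4, 1.5, 2.3]{Kisin10} and \cite[\S\S1.1, 1.3]{Kisin17}. Part (b) follows from \cite[Corollary 2.3.2]{Kisin17} on taking Lie algebras. Part (c) is \cite[Theorem 2.2.3]{Kisin17}, together with the description of isogeny classes in \cite[\S1.4]{Kisin17}.

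\section{Primes that do not divide the discriminant}\label{good}

\begin{lem}\label{reductive}
If $p>2g$ and $p\nmid\Delta(Z)$, then the Zariski closure of $G$ in $\GL(L\otimes\Z_p)$ is reductive.
\end{lem}

\begin{proof}
We may check this over $W$. Put $D=L\otimes W$ and $\Lambda=(\fg\cap\End(L))\otimes W$. Then $\Lambda$ is a direct summand of $\End(D)$ on which the trace form is unimodular.

We first find a split maximal torus. Choose $X\in\Lambda$ whose reduction modulo $p$ has as many distinct eigenvalues as possible. By Hensel's lemma, the generalized eigenspaces lift to an $X$-stable decomposition $D=\bigoplus D_j$. The operator $\ad X$ is topologically nilpotent on the diagonal blocks of $\End(D)$ and invertible on the others. Hence $\Lambda=\fc\oplus\fc'$, where $\fc$ is block diagonal and $\fc'$ has zero diagonal blocks. The two summands are orthogonal, so $\fc$ is unimodular.

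Each $Y\in\fc$ has a single eigenvalue on each $D_j/pD_j$. Otherwise, for all but finitely many $t\in k$, the reduction of $X+tY$ would have more than one eigenvalue on some block and disjoint spectra on different blocks, contrary to the choice of $X$. Put $\tau_j(Y)=\tr(Y|D_j)$ and let $r_j<p$ be the rank of $D_j$. Computing $\tr(Y^2)$ and polarizing, we find
\[
\tr(YY')\equiv\sum_j r_j^{-1}\tau_j(Y)\tau_j(Y')\pmod p\qquad(Y,Y'\in\fc).
\]
The map $Y\mapsto(\tau_j(Y))_j$ is therefore injective on $\fc/p\fc$, and so on $\fc$. It vanishes on brackets, so $\fc$ is Abelian. Now $\fc\otimes K$ contains the generalized kernel of $\ad X$ on $\fg\otimes K$, which contains a Cartan subalgebra. Thus $\fc\otimes K=\Lie T$ for a maximal torus $T$ of $G_K$. The characters $\det(\,\cdot\,|D_j\otimes K)$ of $T$ are defined over $K$, and their differentials $\tau_j$ span the dual of $\Lie T$. Hence $T$ is split.

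Next we show that $D$ is the sum of its weight spaces. The weights of $T$ on $D\otimes K$ generate $X^*(T)$, and elements of $\fc$ have integral eigenvalues, so $\fc\subseteq X_*(T)\otimes W$. The trace form is integral on the larger lattice and unimodular on the smaller one. Therefore
\begin{equation}\label{cochar}
\fc=X_*(T)\otimes W.
\end{equation}
Let $\Sigma$ be the set of cocharacters of $T$ whose weights lie in $\{0,1\}$. Its span in $X_*(T)\otimes\Q$ is stable under the Weyl group, so it is the cocharacter space of a maximal torus of a connected normal subgroup of $G_K$. Over $\C$, this subgroup contains every cocharacter of $G$ with weights in $\{0,1\}$. These include all Galois conjugates of the Hodge cocharacter of $h$, which generate the Mumford--Tate group $G$. Thus $\Sigma$ spans $X_*(T)\otimes\Q$. By \eqref{cochar}, the differentials of the elements of $\Sigma$ are commuting idempotents of $\End(D)$, and they separate the weights. So $D$ is the direct sum of its weight spaces, and
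\[
\Lambda=\fc\oplus\bigoplus_\alpha WX_\alpha
\]
for suitable root vectors $X_\alpha$. Each root pairs non-trivially with an element of $\Sigma$, so $X_\alpha^2=0$.

Write $[X_\alpha,X_{-\alpha}]=c\,\alpha^\vee$, where $\alpha^\vee\in\fc$ is the coroot. Applying $\alpha$ gives $2c\in W$, so $c\in W$. Moreover,
\[
c\tr\bigl((\alpha^\vee)^2\bigr)=2\tr(X_\alpha X_{-\alpha}),
\]
and the right side is a unit because $\Lambda$ is unimodular. Thus $c$ is a unit, and we may assume $c=1$. The torus $T$ and the $X_\alpha$ with $\alpha$ simple form a pinning of $G_K$. It determines a split reductive model $\cG'$ over $W$. The group $\cG'(W)$ is generated by $T(W)$ and the elements $1+tX_{\pm\alpha}$, with $\alpha$ simple and $t\in W$. All of these preserve $D$. By \cite[1.7.6]{BT}, the inclusion of $G_K$ extends to a homomorphism $\cG'\to\GL(D)$. As $p\ne2$, it is a closed immersion \cite[Corollary 1.3]{PY}. So $\cG'$ is the closure of $G_K$.
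\end{proof}

\section{The angles between two lattices}\label{angles}

Let $O$ be a discrete valuation ring with field of fractions $E$, and let $M$ be a free $O$-module of finite rank with an $O$-valued symmetric bilinear form. Let $\Lambda_1$ and $\Lambda_2$ be submodules with non-zero Gram determinants $\delta_1$ and $\delta_2$. Write $e_i$ for the orthogonal projection of $M\otimes E$ onto $\Lambda_i\otimes E$, and set
\begin{equation}\label{defu}
u=e_1(1-e_2)\big|_{\Lambda_1\otimes E},\qquad \chi(T)=\det(T-u).
\end{equation}

\begin{lem}\label{denominator}
The polynomial $\delta_1\delta_2\,\chi(T)$ has coefficients in $O$.
\end{lem}

\begin{proof}
Let $(x_i)$ and $(y_a)$ be bases of $\Lambda_1$ and $\Lambda_2$. Put $S=(\langle x_i,x_j\rangle)$ and $Q=(\langle x_i,(1-e_2)x_j\rangle)$, so that $u$ has matrix $S^{-1}Q$. By Jacobi's identity, $\delta_1$ times a minor of $S^{-1}$ is, up to sign, a minor of $S$. For index sets $I$ and $J$ of equal size, the formula for a Schur complement gives
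\[
\delta_2\det Q_{I,J}=\det\begin{pmatrix}\langle y_a,y_b\rangle&\langle y_a,x_j\rangle\\ \langle x_i,y_b\rangle&\langle x_i,x_j\rangle\end{pmatrix}_{i\in I,\ j\in J}\in O.
\]
By the Cauchy--Binet formula, each coefficient of $\chi$ is, up to sign, a sum of products of a minor of $S^{-1}$ and a minor of $Q$.
\end{proof}

We shall apply this as follows. Suppose that $p>2g$ and $p\nmid\Delta(Z_1)\Delta(Z_2)$, and let $A$ represent a point of $\overline{Z_1}\cap\overline{Z_2}$. By Lemma \ref{reductive}, Theorem \ref{kisin} applies to both $Z_1$ and $Z_2$. For each prime $v$, it transports $\fg_i\cap\End(L)$ to a lattice
\[
\Lambda_{i,v}\subseteq\End(H_v)\qquad(i=1,2),
\]
whose Gram determinant for the trace form is $\pm\Delta(Z_i)$. Let $e_{i,v}$, $u_v$ and $\chi_v$ be defined as in \eqref{defu}. Consider the following condition.

\medskip
\begin{quote}
$(*)$\quad The $\chi_v$ are all equal to one polynomial $\chi\in\Q[T]$, whose roots lie in $[0,1]$. Moreover, if $\chi(T)=T^sf(T)$ with $f(0)\ne0$, then $f(u_p)$ maps $\Lambda_{1,p}\otimes K$ into $\Lambda_{2,p}\otimes K$.
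\end{quote}
\medskip

\begin{cor}\label{integer}
If $(*)$ holds, then $f\in\Z_p[T]$, and
\[
m=\Delta(Z_1)\Delta(Z_2)\,|f(0)|
\]
is an integer with $1\le m\le\Delta(Z_1)\Delta(Z_2)$.
\end{cor}

\begin{proof}
By Lemma \ref{denominator}, the rational polynomial $\Delta(Z_1)\Delta(Z_2)\chi$ is integral at every prime. The number $|f(0)|$ is the product of the non-zero roots of $\chi$, so it lies in $(0,1]$.
\end{proof}

\section{Proof of the Main Lemma}\label{main}

In this section, $D$ is a free $W$-module of finite rank. If $X\in\End(D)$ is idempotent modulo $p$, then
\[
X^\infty=\lim_{j\to\infty}X^{p^j}
\]
is an idempotent congruent to $X$. Indeed, by Hensel's lemma, $D$ is the sum of two $X$-stable submodules on which $X\equiv1$ and $X\equiv0$ respectively.

\begin{lem}\label{idempotent}
Let $\cG\subseteq\GL(D)$ be a closed reductive subgroup scheme with Lie algebra $\Lambda$, and let $F$ be $\cG$-split. Suppose that $X\in\Lambda$ reduces to an idempotent with image $F/pF$. Then the image of $X^\infty$ is $\cG$-split.
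\end{lem}

\begin{proof}
Let $\mu$ be a cocharacter which splits $F$. Its differential $P\in\Lambda$ is an idempotent with image $F$. Decompose
\[
\Lambda=\Lambda^{-1}\oplus\Lambda^0\oplus\Lambda^1
\]
under $\mu$, so that $[P,Y]=wY$ for $Y\in\Lambda^w$. An element $Y\in\Lambda^{\pm1}$ has square zero. Hence $1+Y=\exp Y$ lies in $\cG(K)\cap\GL(D)=\cG(W)$.

It is enough to show that $X^\infty$ is conjugate to $P$ under $\cG(W)$. Modulo $p$, the difference $X-P$ kills $F$ and has image in $F$. So $X\equiv P+Y$ for some $Y\in\Lambda^1$. Since $PY=Y$ and $YP=0$, we have $(1+Y)(P+Y)(1-Y)=P$. We may therefore assume that $X\equiv P\pmod p$.

Suppose that the components $X_1$ and $X_{-1}$ of $X$ are divisible by $p^j$, with $j\ge1$. Modulo $p^{j+1}$, conjugation by $(1+X_1)(1-X_{-1})$ adds to $X$ the element
\[
[X_1-X_{-1},P]=-X_1-X_{-1}.
\]
The new components of weight $\pm1$ are thus divisible by $p^{j+1}$. Passing to the limit, we may assume that $X$ commutes with $P$. Then $X^\infty$ and $P$ are commuting idempotents which are congruent modulo $p$, so they are equal.
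\end{proof}

Now let $\cG_1,\cG_2\subseteq\GL(D)$ be closed reductive subgroup schemes. Assume that the trace form is unimodular on their Lie algebras $\Lambda_1$ and $\Lambda_2$. The projections $e_1$ and $e_2$ then preserve $\End(D)$, and the operator $u$ of \eqref{defu} preserves $\Lambda_1$.

\begin{lem}[\textbf{Main Lemma}]\label{mainlemma}
Let $F_i$ be $\cG_i$-split for $i=1,2$, with $F_1\equiv F_2\pmod{p^n}$ and $n\ge1$. If $n>1$, assume that $\cG_1$ is a torus. Suppose that there is $f\in W[T]$ such that
\[
f(u)\Lambda_1\subseteq\Lambda_2\otimes K\qquad\text{and}\qquad f(0)\not\equiv0\pmod{p^n}.
\]
Then there is a direct summand $F\equiv F_1\pmod p$ which is both $\cG_1$-split and $\cG_2$-split.
\end{lem}

\begin{proof}
Let $\mu_i$ be a cocharacter of $\cG_i$ which splits $F_i$, and let $P_i\in\Lambda_i$ be its differential. Let $N$ be the module of endomorphisms of $D/p^nD$ which kill the common reduction of $F_1$ and $F_2$ and have image inside it. Then $N$ is the weight $1$ part of $\End(D/p^nD)$ for $\mu_1$, and also for $\mu_2$. Since $e_i$ commutes with the adjoint action of $\cG_i$, both $e_1$ and $e_2$ preserve $N$.

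Modulo $p^n$ we have $P_1-P_2\in N$, and hence
\[
(1-e_2)P_1=(1-e_2)(P_1-P_2)\in N.
\]
It follows that $u^jP_1\in N$ modulo $p^n$ for all $j\ge1$. Thus
\[
f(u)P_1\equiv f(0)P_1+Y\pmod{p^n},\qquad Y\in N\cap(\Lambda_1/p^n\Lambda_1).
\]
If $n=1$, then $f(0)$ is a unit. If $\cG_1$ is a torus, then $\mu_1$ acts trivially on $\Lambda_1$, so $Y=0$. In either case,
\[
X=f(0)^{-1}f(u)P_1
\]
lies in $\End(D)$ and reduces modulo $p$ to an idempotent with image $F_1/pF_1=F_2/pF_2$. As the $\Lambda_i$ are direct summands of $\End(D)$, the hypothesis on $f$ gives $X\in\Lambda_1\cap\Lambda_2$. By Lemma \ref{idempotent}, applied to each group in turn, we may take $F$ to be the image of $X^\infty$.
\end{proof}

\begin{cor}\label{lifting}
Suppose that $p>\max(2g,\Delta(Z_1)\Delta(Z_2))$ and that $(*)$ holds at a point $A$ of $\overline{Z_1}\cap\overline{Z_2}$. Then $A$ has a lift to $W$ which belongs to both $Z_1$ and $Z_2$.
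\end{cor}

\begin{proof}
By Corollary \ref{integer}, we have $1\le m<p$, so $f(0)$ is a unit of $W$. Apply the Main Lemma with $D=H_p$ and $n=1$, taking for $F_1$ and $F_2$ the filtrations given by Theorem \ref{kisin}(a). By the converse statement there, the resulting $F$ defines a lift which belongs to both subvarieties.
\end{proof}

\section{Proof of Theorem \ref{point}}\label{proofpoint}

We keep the notation of section \ref{angles}, and let $\fa_1,\fa_2\subseteq\End^0(A)$ be the subspaces given by Theorem \ref{kisin}(b).

\begin{lem}\label{central}
If $\pi$ centralizes $\Lambda_{1,v}$ for all $v$, then $(*)$ holds.
\end{lem}

\begin{proof}
By hypothesis, $\Lambda_{1,v}\otimes K_v=\fa_1\otimes K_v$. Let $\dagger$ be the Rosati involution, and put
\[
\fm=\{a\in\End^0(A):a+a^\dagger\in\Q\}.
\]
The form $(a,b)=\tr(ab^\dagger)$ is positive definite on $\fm$. Each $\fa_i$ lies in $\fm$ and contains $1$, so it is stable under $\dagger$. Its orthogonal complement in $\fm$ is therefore the same for $(\ ,\ )$ as for the trace form. Let $e_i:\fm\to\fa_i$ be the orthogonal projection.

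Since $\pi\in G_i(K_v)$, the projection $e_{i,v}$ commutes with conjugation by $\pi$. By Theorem \ref{kisin}(b), it maps $\fm\otimes K_v$ into $\fa_i\otimes K_v$. Also, $a-e_{i,v}a$ is orthogonal to $\fa_i$. Hence $e_{i,v}$ agrees with $e_i$ on $\fm$. It follows that every $u_v$ is obtained by extension of scalars from the single $\Q$-linear map
\[
u=e_1(1-e_2):\fa_1\to\fa_1.
\]
For $a,b\in\fa_1$, we have
\[
(ua,b)=\bigl((1-e_2)a,(1-e_2)b\bigr).
\]
So $u$ is self-adjoint, its eigenvalues lie in $[0,1]$, and its kernel is $\fa_1\cap\fa_2$. In particular $u$ is semisimple, and $uf(u)=0$. The image of $f(u)$ is therefore contained in $\fa_2$.
\end{proof}

Now suppose that the reduction of $x$ lies on $\overline Z$ and that $p>\max(2g,\Delta(x)\Delta(Z))$. Take $Z_1=\{x\}$ and $Z_2=Z$. The group $G_1$ is a torus and $\pi\in G_1(K_v)$, so Lemma \ref{central} applies. By Corollary \ref{lifting}, there is an Abelian scheme which belongs to both $\{x\}$ and $Z$. Hence $x\in Z$, contrary to the hypothesis. \qed

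\begin{remark}\label{supersingular}
If $A$ is supersingular, then $\End^0(A)$ has dimension $4g^2$, so $\pi$ is a scalar by \eqref{tate}. Lemma \ref{central} and Corollary \ref{lifting} then prove Theorem \ref{general} at $A$, for arbitrary $Z_1$ and $Z_2$.
\end{remark}

\begin{remark}
For two CM points of $\mathcal A_1$ with discriminants $d_1$ and $d_2$, we have $\fa_i=\Q(\sqrt{d_i})$. The eigenvalues of $u$ are $0$ and $1-t^2/(d_1d_2)$, where $t=\frac12\tr(\sqrt{d_1}\sqrt{d_2})$. Thus $m=d_1d_2-t^2$ whenever $\fa_1\ne\fa_2$.
\end{remark}

\section{Proof of Theorem \ref{depth}}

We may assume that $n\ge1$. Take $Z_1=\{x\}$ and $Z_2=Z$, and apply Theorem \ref{kisin} to the two given Abelian schemes. The isomorphism modulo $p^n$ identifies their special fibres. Their Hodge filtrations $F_1,F_2\subset H_p$ are then congruent modulo $p^n$, and $F_i$ is $\cG_i$-split. The group $\cG_1$ is a torus, and $(*)$ holds by Lemma \ref{central}.

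If $f(0)$ were not divisible by $p^n$, the Main Lemma and Theorem \ref{kisin}(a) would give a lift belonging to both $\{x\}$ and $Z$. This is impossible, as $x\notin Z$. Hence $p^n$ divides the integer $m$ of Corollary \ref{integer}, and
\[
p^n\le m\le\Delta(x)\Delta(Z).
\]
This proves the theorem. \qed

\section{Proof of Theorem \ref{general}}\label{proofgeneral}

By Corollary \ref{lifting}, it is enough to prove $(*)$ at every point $A$ of $\overline{Z_1}\cap\overline{Z_2}$. In general neither Lie algebra is spanned by endomorphisms of $A$, and we use algebraic cycles instead.

\begin{theorem}[OpenAI, Milne]\label{cycles}
Every rational Hodge class on a complex Abelian variety with complex multiplication is algebraic. For Abelian varieties over $k$ and $\ell\ne p$, the Tate conjecture holds, numerical equivalence agrees with $\ell$-adic homological equivalence, and the Hodge standard conjecture holds.
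\end{theorem}

The first assertion is the main theorem of \cite{OpenAI}. Milne \cite{Milne99}, \cite{Milne02} showed that it implies the others. We use the Hodge standard conjecture in the following form. If $\theta$ is an ample class on an Abelian variety of dimension $d$ over $k$, then $z\mapsto z\cdot z\cdot\theta^{d-4}$ is positive definite on the primitive algebraic classes of codimension $2$.

Numerical equivalence also agrees with crystalline homological equivalence. To see this, work over a sufficiently large finite field $\mathbb F_q$. By Theorem \ref{cycles}, the intersection pairing between cycles of codimensions $j$ and $d-j$ has rank equal to the multiplicity of $q^j$ as an eigenvalue of Frobenius on $H^{2j}$. Frobenius is semisimple on crystalline cohomology and has the same eigenvalues there. So the crystalline cycle classes span the $q^j$-eigenspace of $H^{2j}$ and the $q^{d-j}$-eigenspace of $H^{2d-2j}$. These spaces are dual, and hence a numerically trivial cycle has class zero.

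\medskip
Put $M_v=\End(H_v\otimes K_v)$. The polarization identifies $\End(M_v)$ with the K\"unneth component
\[
H^1(A)^{\otimes4}(2)\subseteq H^4(A^4)(2)
\]
of the cohomology at $v$. Let $\cR$ be the $\Q$-space of algebraic classes in this component. The K\"unneth projectors are algebraic, so by the above $\cR$ is finite dimensional, does not depend on $v$, and embeds in each $\End(M_v)$. The polarization form and its inverse are given by algebraic classes. Hence $\cR$ is an algebra under composition, and the trace of $r\in\cR$ on $M_v$ is an intersection number. In particular, it is rational and independent of $v$. Let $r^*$ be the adjoint of $r$ for the form $(a,b)=\tr(ab^\dagger)$ on $M_v$. The map $r\mapsto r^*$ is induced by a permutation of the factors of $A^4$, so it preserves $\cR$.

We claim that
\begin{equation}\label{positive}
\tr(rr^*)>0\qquad\text{for all non-zero }r\in\cR.
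\end{equation}
Let $\theta=\theta_1+\dots+\theta_4$ be the product polarization of $A^4$. The class $\theta_j^g$ kills $H^1$ of the $j$-th factor. Hence $\theta^{4g-3}r=0$, which means that $r$ is primitive. For the same reason, only the term $(\theta_1\theta_2\theta_3\theta_4)^{g-1}$ contributes to $r\cdot r\cdot\theta^{4g-4}$. This number is thus a fixed non-zero multiple of the fourth tensor power of the polarization form, evaluated at $(r,r)$, and so of $\tr(rr^*)$. By Theorem \ref{cycles}, the form $\tr(rr^*)$ is definite. Taking $r=1$ shows that it is positive, which proves \eqref{positive}. Left multiplication is therefore a faithful representation of $\cR$ on the Euclidean space $\cR\otimes\R$, in which $r^*$ acts as the adjoint of $r$.

The orthogonal projection of $\End(V)$ onto $\fg_i$ is a $G_i$-invariant tensor. It is therefore a Hodge class on $B_i^4$, where $B_i$ is the CM Abelian variety of Theorem \ref{kisin}(c). By Theorem \ref{cycles}, it is the class of an algebraic cycle, which may be taken over $\Qbar$. Specialization is compatible with the $\ell$-adic cycle class maps, and with the de Rham and crystalline ones \cite{GM}. Specializing the cycle and transporting it by the quasi-isogeny, we obtain an element $e_i\in\cR$ which acts on $M_v$ as $e_{i,v}$ for every $v$. It is idempotent. Since $\fg_i$ is stable under $\dagger$, it also satisfies $e_i^*=e_i$.

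Now set
\[
w=e_1(1-e_2)e_1\in\cR.
\]
The $e_i$ act on $\cR\otimes\R$ as orthogonal projections. So the minimal polynomial of $w$ has simple roots, all lying in $[0,1]$. On $M_v$, the element $w$ acts as $u_v$ on the image of $e_1$ and as zero on its kernel. Thus $\tr(u_v^j)=\tr(w^j)$ for $j\ge1$. It follows that $\chi_v$ is a rational polynomial independent of $v$, with roots in $[0,1]$. This is the first part of $(*)$.

Write $\chi_v(T)=T^sf(T)$ with $f(0)\ne0$. As $w$ is semisimple, we have $wf(w)=0$. The element $y=(1-e_2)e_1f(w)$ then satisfies
\[
y^*y=f(w)\,w\,f(w)=0,
\]
so $y=0$ by \eqref{positive}. In the crystalline realization, this says that $f(u_p)$ maps $\Lambda_{1,p}\otimes K$ into $\Lambda_{2,p}\otimes K$. Hence $(*)$ holds, and the theorem follows from Corollary \ref{lifting}. \qed

\end{document}
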